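\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\pa{\partial}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\id{\operatorname{id}}
\def\dist{\operatorname{dist}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\sub}[2]{\vskip 4mm\noindent #1 {\it #2}\par\nopagebreak}
\newcommand{\stm}[2]{\vskip 2mm{\bf #1.} {\it #2}\vskip 2mm}

\begin{document}

\title{On inverse scattering at an arbitrary fixed energy for the planar Newton equation near rotationally symmetric electromagnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We study the Newton equation $\ddot x=-\nabla V(x)+B(x)\dot x$ in the plane at a single energy $E$, for smooth short range fields $(V,B)$. Let $(V_0,B_0)$ be a rotationally symmetric field of any size such that $E>\sup V_0$ and no trajectory of energy $E$ is bounded. We prove that the outgoing velocities at energy $E$ determine the field throughout a neighbourhood of $(V_0,B_0)$. The unknown field is not assumed to be symmetric, compactly supported, or known near infinity. When $B_0=0$, the condition on $E$ is also necessary. As a special case, one sufficiently large energy determines any smooth short range electromagnetic field in the plane. The proof regards the scattering map as the boundary of a complex surface, and continues a holomorphic map from this boundary to the whole surface.

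\section{Introduction}

\sub{1.1}{The Newton equation in the plane}

A particle of unit mass and charge in a static planar electromagnetic field obeys
\begin{equation}
\ddot x=-\nabla V(x)+B(x)\dot x,\qquad B=\begin{pmatrix}0&b\\-b&0\end{pmatrix},\qquad x\in\R^2.\label{newton}
\end{equation}
We fix $\alpha>1$, write $\jp x=(1+|x|^2)^{1/2}$, and assume that $V$ and $b$ are smooth real functions with
\begin{equation}
|\pa^jV(x)|\le\beta_{|j|}\jp x^{-\alpha-|j|},\qquad |\pa^jb(x)|\le\beta_{|j|+1}\jp x^{-\alpha-1-|j|}\label{decay}
\end{equation}
for all multiindices $j$. The best constants in \eqref{decay} are seminorms, which turn the set of these fields into a Fr\'echet space $\cal F$. The energy $E=\frac12|\dot x|^2+V(x)$ is conserved.

\sub{1.2}{Scattering data}

Given $v_-\ne0$ and $x_-$, exactly one solution satisfies $x(t)=v_-t+x_-+o(1)$ and $\dot x(t)\to v_-$ as $t\to-\infty$. If it escapes to infinity as $t\to+\infty$, then $x(t)=v_+t+x_++o(1)$; see [No], [Jo1]. The map $(v_-,x_-)\mapsto(v_+,x_+)$ is the scattering map. We use only its velocity valued component at one energy,
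$$
a_E(v_-,x_-)=v_+,\qquad |v_-|^2=2E,\quad v_-\cdot x_-=0 .
$$
Equality of two such functions includes equality of their domains. The data $a_E$ depend on two variables, as does the field.

\sub{1.3}{Rotationally symmetric fields}

Suppose that $V_0$ and $b_0$ depend only on $r=|x|$. We call $E>0$ a {\it regular energy} for $(V_0,B_0)$ if $E>\sup V_0$ and
\begin{equation}
2(E-V_0)-rV_0'>r|b_0|\sqrt{2(E-V_0)}\qquad\text{for all }r>0.\label{regular}
\end{equation}
For $E>\sup V_0$, condition \eqref{regular} holds exactly when no trajectory of energy $E$ is bounded. Indeed, if it fails then equality occurs at some radius, and this gives a circular orbit. The converse is part of Lemma 2.1.

\sub{1.4}{Main results of the work}

\stm{Theorem 1.1}{Let $(V_0,B_0)\in\cal F$ be rotationally symmetric, and let $E$ be a regular energy for it. Then $(V_0,B_0)$ has a neighbourhood in $\cal F$ on which the map $(V,B)\mapsto a_E$ is injective.}

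There is no smallness condition on $(V_0,B_0)$, so the trajectories may be strongly deflected and focused. For potentials, the range of energies cannot be enlarged.

\stm{Proposition 1.1}{Let $(V_0,0)\in\cal F$ be rotationally symmetric, and suppose that $E>0$ is not a regular energy for it. Then every neighbourhood of $(V_0,0)$ in $\cal F$ contains two different fields with the same $a_E$.}

A change of the unit of time replaces $(V,B,E)$ by $(V/E,B/\sqrt E,1)$. So Theorem 1.1 for the zero field has the following consequence.

\stm{Corollary 1.1}{There is an integer $M=M(\alpha)$, and for each $\beta>0$ a number $E_0(\alpha,\beta)$, with the following property. If two fields in $\cal F$ satisfy \eqref{decay} with $\beta_0,\dots,\beta_M\le\beta$ and have the same $a_E$ for one $E\ge E_0$, then they are equal.}

We do not prove uniqueness for arbitrary pairs of non-trapping fields. We also use \eqref{decay} for all $j$, so fields that are only $C^2$ are not covered. The method is specific to dimension two.

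\sub{1.5}{Historical remarks}

Novikov [No] recovered $V$ from the high energy limit of the scattering map. Jollivet [Jo1], whose paper is our starting point, recovered $(V,B)$ from the limit of its velocity valued component. Both results need an unbounded set of energies.

At one large energy, uniqueness is known for fields supported in a fixed compact set [No], [Jo2], by reduction to boundary rigidity [GN], [DPSU]. Novikov conjectured that compact support is unnecessary [No, Conjecture B]. The electromagnetic version is stated as an open problem in [Jo3], with bounds on two derivatives of $V$ and one of $B$. It is solved there when $B$ vanishes and $V$ is rotationally symmetric outside a ball, by means of the inversion formulas of [F], [KKS]. Corollary 1.1 settles the planar problem for smooth fields. At energies that need not be large, the classical results [F], [KKS] compare symmetric potentials with each other. The recent semiclassical results of Nicoleau [Ni] concern dimension at least three and require compact support or symmetry. Proposition 1.1 is essentially the wave guide ambiguity of seismology [GM]. In quantum mechanics the analogue of Corollary 1.1 fails even for small rapidly decreasing potentials [GrN].

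Two difficulties are inherent in the planar problem. First, distant trajectories do not determine the field near infinity: for $k\ge2$ the function $\re(x_1+ix_2)^{-k}$ has integral zero over every line that misses the origin [He]. Second, conjugate points are unavoidable [GrG], [GMT]. They invalidate the usual energy identities and permit cancellation of singularities [MSU].

We work with the transport twistor space of Bohr and Paternain [BP1], [BP2], which goes back to constructions such as that of LeBrun and Mason [LM]. Its blow-down and its biholomorphisms are studied in [BMP1], [BMP2]. The idea of filling in the outside of a boundary is taken from Lempert [Le], and the foliation by holomorphic curves from Gromov [Gr]. The argument was suggested by Reeb stability for confoliations [ET]. The main new step is continuation across the corner of the twistor space. Conjugate points make this corner concave, and at a concave boundary holomorphic coordinates need not exist [Hi].

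\sub{1.6}{Structure of the paper}

Section 2 attaches to a field an almost complex structure on $\C^2$ and states four lemmas about it. In Section 3 we show that fields with equal data have isomorphic structures (Theorem 3.1), and deduce Theorem 1.1. Proposition 1.1 is proved there too. Lemmas 2.1--2.3 are proved in Section 4, and Lemma 2.4 in Section 5.

\section{Complex structures}

We may assume $\alpha<2$, and we put $\gamma=\alpha-1$. We call $(V_0,B_0)$ the background. Constants may depend on it and on $E$.

A function $f(x,\theta)$ belongs to $S^s$ if each derivative with $j$ differentiations in $x$, and any number in $\theta$, is $O(\jp x^{s-j})$. We use the same notation with $p$ in place of $x$. The phrase ``$f=O(\ep)$ in $S^s$'' means that $f\in S^s$ and that any prescribed finite set of its seminorms can be made smaller than $\ep$ by shrinking the neighbourhood of the background. Only finitely many smallness conditions will be imposed.

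\sub{2.1}{Trajectories}

Put $N=(1-V/E)^{1/2}$, $m=-b/\sqrt{2E}$, $e(\theta)=(\cos\theta,\sin\theta)$ and $e^\bot=de/d\theta$. When parametrized by arc length, the trajectories of energy $E$ are the orbits of
\begin{equation}
X=e(\theta)\cdot\nabla_x+k\,\pa_\theta,\qquad k=e^\bot(\theta)\cdot\nabla\log N+m/N.\label{X}
\end{equation}
The function $k$ determines $(V,B)$, since $N\to1$ at infinity. Condition \eqref{regular} reads $(rN_0)'>r|m_0|$. A direct calculation shows that $X$ lies in the kernel of the closed form
\begin{equation}
\Omega=d\xi-m\,dx_1\wedge dx_2,\qquad \xi=N\,e(\theta)\cdot dx.\label{Omega}
\end{equation}
Let $\theta_\pm$ be the direction of $v_\pm$ and let $p_\pm=x_\pm\cdot e^\bot(\theta_\pm)$. These are functions of $(x,\theta)$ that are constant along orbits. Put $D_\pm=\{\pm x\cdot e(\re\theta)\ge-c\jp x\}$, where $c>0$ is small.

\stm{Lemma 2.1}{For fields near the background, all trajectories escape in both directions. On $D_\pm$ the pair $(\theta_\pm-\theta,\ p_\pm-x\cdot e^\bot)$ belongs to $S^{-\alpha}\times S^{-\gamma}$, and differs by $O(\ep)$ in this class from its background value. The map $S:(\theta_-,p_-)\mapsto(\theta_+,p_+)$ is a diffeomorphism of the cylinder and is determined by $a_E$. For the background, $S_0(\theta,p)=(\theta+\delta_0(p),p)$ with $\delta_0\in S^{-\alpha}$. Moreover $S_0^{-1}S-\id=O(\ep)$ in $S^{-\alpha}\times S^{-\gamma}$.}

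\sub{2.2}{The twistor space and its extension}

Now let $\theta=\vartheta+i\eta$ be complex, and put $\mu=e^{i\theta}$ and $z=x_1+ix_2$. The twistor space ${\cal T}=\{(z,\mu):|\mu|<1\}$ is the complex surface whose $(0,1)$ vectors are spanned by the commuting fields $\pa_{\bar\mu}$ and
\begin{equation}
\mu X=\pa_{\bar z}+\mu^2\pa_z+\mu\bigl(\pa_{\bar z}\log N+i\mu m/N-\mu^2\pa_z\log N\bigr)\pa_\mu.\label{muX}
\end{equation}
The fibres $\{z=\text{const}\}$ and the surface $\{\mu=0\}$ are complex curves. The form $dz-\mu^2d\bar z$ has type $(1,0)$, and $\Omega$ has type $(2,0)$ for $\mu\ne0$. For the zero field, $(\mu,z-\mu^2\bar z)$ are holomorphic coordinates.

We shall place $\cal T$ in $\C^2$, with coordinates $(\Lambda,w)$ and standard structure $J_*$. For $\Lambda\ne0$ we write
$$
\Lambda=e^{i\omega},\qquad w=2i\Lambda p .
$$
Sizes are measured in the metric $|d\Lambda|^2+\jp w^{-2}|dw|^2$. Where $\im\omega$ is bounded, this is equivalent to $|d\omega|^2+\jp p^{-2}|dp|^2$. The direction of decreasing $\im\omega$, with $\re\omega$ and $p$ fixed, is called {\it downward}.

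\stm{Lemma 2.2}{For fields near the background there are a smooth almost complex structure $J$ on $\C^2$, a domain $Z$, a closed set $\Pi$, and a biholomorphism $\beta:{\cal T}\to(Z,J)$ with the following properties. Put $O=\C^2\setminus\bar Z$.
\begin{itemize}
\item[(i)] $J-J_*=O(\ep\jp w^{-\alpha})$ together with its derivatives, and $J=J_*$ for large $|\Lambda|$. The structure $J$ is integrable off $\Pi$.
\item[(ii)] $Z=\{\Lambda=0\}\cup\{\im\omega>g(\re\omega,p)\}$. The function $g$ is continuous, and smooth on each side $\pm\im p\ge0$. With its derivatives in $\re\omega$, it differs by $O(\ep)$ from a bounded background function $\varphi(p)$. The edge $G=\pa Z\cap\{\im p=0\}$ is $\{\im p=0,\ \im\omega=\varphi(p)\}$. Every point of $\pa Z\setminus G$ lies on a $J$-complex curve in $\pa Z$.
\item[(iii)] Put $y_1=\im\omega-\varphi(\re p)$ and $y_2=\im p/\jp p$. For some constant $L$,
$$
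\bar Z\subset\{y_1\ge-L|y_2|\},\qquad G\subset\Pi\subset\{y_1\le-4L|y_2|\}.
$$
On $\bar Z\cap\{\im\omega\le C\}$, the distances to $\Pi$ and to $G$ are comparable.
\item[(iv)] Near $G$ there are coordinates $(\theta,p)$, with $\theta=\omega-h_-(p)$ and $h_-$ smooth, in which $G$ is the real cylinder and $J$ is standard to infinite order along $G$.
\item[(v)] The sets $Z$, $\Pi$ and the restriction of $J$ to $O$ depend only on $S$. Near $\mu=0$ the map $\beta$ depends only on the background, and equals $(\mu/N_0,\ z+c_0(z)\mu)+O(|\mu|^2)$ with $c_0$ bounded.
\item[(vi)] $\beta$ is smooth up to $|\mu|=1$. It sends a boundary point to the point of $G$ with coordinates $(\theta_-,p_-)$. Let $\beta'$ belong to another field with the same $S$. Let $u$ be a smooth map of the closed unit disc that sends the open disc into $Z$ and agrees with $\beta'(z,\cdot)$ to infinite order on the circle. Then $\beta^{-1}\circ u$ extends smoothly to the closed disc, with boundary values in $\{|\mu|=1\}$.
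\end{itemize}}

Thus $G$ is the space of trajectories, and the two faces $\pa Z\setminus G$ lie over $x=\infty$.

\stm{Lemma 2.3}{There is a diffeomorphism $\Gamma(\lambda,\zeta)$ of $\C^2$ such that each leaf $\Gamma(\lambda,\cdot)$ is $J$-holomorphic, and such that the following hold.
\begin{itemize}
\item[(i)] Both components of $\Gamma-\id$ are $O(\ep\jp\zeta^{-\gamma})$, together with their derivatives along $\pa_\lambda$, $\jp\zeta\pa_\zeta$ and the conjugate fields.
\item[(ii)] Let $u=(u_1,u_2):\C\to\C^2$ be $J$-holomorphic with $u_1$ bounded. Suppose that $\jp\zeta|\nabla u_1|$, $|\nabla u_2|$ and $\jp\zeta/\jp{u_2}$ are bounded by a fixed constant. Then $u=(\lambda',A\zeta+A')+O(\ep\jp\zeta^{-\gamma})$ for some constants $\lambda',A,A'$. If $A=1$ and $A'=0$, then $u=\Gamma(\lambda',\cdot)$.
\item[(iii)] If the leaves with $\lambda$ in some open set avoid $\Pi$, then $\Gamma$ is $(J_*,J)$-holomorphic for these $\lambda$.
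\end{itemize}}

\sub{2.3}{Matchings}

Consider two fields with the same $a_E$. They give structures $J_1,J_2$ with the same $Z$ and $\Pi$, and $J_1=J_2$ on $O$. A {\it matching} on an open set $Y\subset\C^2$ is a smooth $(J_1,J_2)$-holomorphic map $\Phi:Y\to\C^2$ that equals the identity on $Y\setminus Z$.

Pseudoholomorphic maps satisfy a second order elliptic system with scalar principal part. They therefore have the unique continuation property [A]. In particular, two matchings on downward closed sets agree wherever both are defined.

In a given chart we write $W=\Phi-\id$ and $|\Phi|_1=(|W|^2+|dW|^2)^{1/2}$. We use the charts $(\omega,q)$, where either $q=(p-p_1)/\jp{p_1}$ with $|q|<1/2$, or $q=\log p$ with $|p|>1$. Pseudoconvexity always refers to $J_1$.

\stm{Lemma 2.4}{Let $U=\{|\im\omega|<C_1,\ q\in D\}$ be an open set in one of these charts, where $C_1$ is a fixed large constant. Let $K\subset U$ be relatively closed, with $U\setminus K$ downward closed in $U$. Let $\chi=\chi^0+\kappa|\im p|$, where $\kappa>0$ and $\chi^0$ is smooth and strictly decreasing in $\im\omega$. Suppose that $\Sigma=K\cap\{\chi\ge0\}$ is compact. Suppose also that, near $\Sigma$, the functions $\chi^0\pm\kappa\im p$ have strictly pseudoconvex sublevel sets and $d\chi^0=-d\im\omega+O(\ep)$.

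Then every matching on $U\setminus K$ with $|\Phi|_1\le C\ep$ extends to a matching on $U\setminus(K\cap\{\chi\le0\})$ with $|\Phi|_1\le C'\sqrt\ep$. The constant $C'$ and the required smallness of $\ep$ do not depend on $D$, $K$, $\chi$ or $p_1$.}

\section{Holomorphic continuation and inverse scattering}

\sub{3.1}{The global matching}

Let $\Gamma_1,\Gamma_2$ be the maps of Lemma 2.3 for two fields with the same $a_E$.

\stm{Theorem 3.1}{The diffeomorphism $\Phi_0=\Gamma_2\circ\Gamma_1^{-1}$ is a matching on $\C^2$.}

\begin{proof}
Write $\lambda=e^{i\tau}$, and regard $\tau$ as a function that is constant on the $J_1$-leaves. Where $\im\omega$ is bounded, $\tau-\omega=O(\ep)$ in $S^{-\gamma}$. Fix $p_0\in\C$. On the line $\{p=p_0\}$ the set $O$ has the form $\{\im\tau<g_0(\re\tau)\}$, where the derivatives of $g_0$ are $O(\ep)$. Put
$$
\rho=g_0(\re\tau)-\im\tau,\qquad Y_t=\{\rho>t\}.
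$$
Each $Y_t$ is downward closed and is a union of leaves. For large $t$ we have $Y_t\subset O$, so that $\Phi_0=\id$ on $Y_t$ by Lemma 2.3(ii). Let $t_*$ be the infimum of those $t\ge0$ for which $\Phi_0$ is a matching on $Y_t$. In Steps 1--4 we assume $t_*>0$ and reach a contradiction. Put $r=e^{\rho-t_*}-1$.

{\it Step 1. Barriers.} Let $s(q)$ be a smooth function with
\begin{equation}
\Delta s>c\jp p^{-\gamma}(|\nabla s|+|\nabla^2s|),\label{sub}
\end{equation}
where $c>0$ is fixed. We claim that $r+\delta s$ has strictly pseudoconvex sublevel sets where $|r|\le1/10$, provided that $\delta>0$ and $\delta|\nabla s|$ are small.

Put $\ep'=\ep\jp p^{-\gamma}$. Let $v_0=\pa_q+O(\ep')$ be the $(1,0)$ vector tangent to the leaf, and let $v_1=\pa_\omega+O(\ep')$ be a second $(1,0)$ vector. The Levi form $H_r$ of $r$ satisfies
$$
H_r(v_0,v_0)=0,\qquad H_r(v_1,v_1)>0,\qquad |H_r(v_0,v_1)|\le C\ep'.
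$$
The complex tangent to a level set of $r+\delta s$ is $v_0+c_1v_1$ with $|c_1|\le C\delta|\nabla s|$. On this vector the Levi form of $r+\delta s$ is at least $\delta\bigl(\Delta s/5-C\ep'(|\nabla s|+|\nabla^2s|)\bigr)$, which is positive. This proves the claim. On a compact set, the property persists when we add $\pm\kappa\im p$ with $\kappa$ small.

{\it Step 2. Finite values of $p$.} Call $p_1$ good if, for some $\delta_1>0$, the matching $\Phi_0$ on $\{r>0\}$ extends to a matching on
$$
\{r>0\}\cup\{r>-\delta_1,\ |p-p_1|<\delta_1\}.
$$
The point $p_0$ is good, because $t_*>0$ makes the added set a subset of $O$.

Suppose that $p_1$ is good, and use the chart $q=(p-p_1)/\jp{p_1}$. The extension exists on $\{r>0\}\cup\{r>-\delta_1,\ |q|<2q_0\}$ for some $q_0>0$. On $\{r\ge0\}$ it has the same $1$-jet as $\Phi_0$. After decreasing $q_0$ and $\delta_1$ we therefore have $|\Phi|_1\le C\ep$. Let $K$ be the complement of this set in $U$, with $D=\{q_0<|q|<1/2\}$. Take
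$$
\chi=r+\delta(|q|^{-2}-9)+\kappa|\im p|,\qquad 0<\kappa\ll\delta\ll\delta_1 .
$$
Condition \eqref{sub} holds for $s=|q|^{-2}-9$. On $K$ we have $\chi<0$ near both boundary circles of $D$, so $\Sigma$ is compact. By Lemma 2.4, all points with $|q|<1/4$ are good. Hence every point of $\C$ is good.

{\it Step 3. Infinity.} By Step 2, compactness and uniqueness, we have a matching on $\{r>0\}\cup\{r>-\delta_1,\ |p|<2\}$. Decreasing $\delta_1$, we again have $|\Phi|_1\le C\ep$. Use the chart $q=\log p$ with $D=\{1<|p|<R\}$, and take
$$
\chi=r+\delta\bigl(1+|p|^{-\gamma}-\sigma\log|p|\bigr)+\kappa|\im p|,\qquad R=e^{3/\sigma}.
$$
Here $0<\sigma\le1$, the number $\delta\ll\delta_1$ is independent of $\sigma$, and $\kappa$ is small depending on $\sigma$. Condition \eqref{sub} holds and $\Sigma$ is compact. Lemma 2.4 extends the matching to $\{r>-\delta/2,\ |p|<e^{1/(2\sigma)}\}$. Let $\sigma\to0$. We obtain a matching $\Phi$ on $Y_t$ for some $0<t<t_*$, with $|\Phi|_1\le C'\sqrt\ep$ on $Y_t\setminus Y_{t_*}$.

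{\it Step 4. The extension is $\Phi_0$.} Apply Lemma 2.3(ii) for $J_2$ to the curves $\Phi\circ\Gamma_1(\lambda,\cdot)$. This gives continuous functions $\lambda',A,A'$ of $\lambda$. Write $\Phi=(\Phi^\Lambda,\Phi^w)$. Since $\Phi$ is holomorphic and $d\Phi$ is bounded, Lemma 2.2(i) gives
$$
\pa_{\bar\Lambda}\Phi^\Lambda=O(\jp w^{-\alpha}),\qquad \pa_{\bar\Lambda}\Phi^w=O(\jp w^{-\gamma}).
$$
As $w\to\infty$ we have $\Phi^\Lambda\to\lambda'(\Lambda)$ and $\Phi^w/w\to A(\Lambda)$, locally uniformly in $\Lambda$. So $\lambda'$ and $A$ are holomorphic. They equal $\lambda$ and $1$ for the leaves in $Y_{t_*}$, hence for all leaves in $Y_t$. Then $\Phi^w-w\to A'(\Lambda)$, and the same reasoning gives $A'=0$. By Lemma 2.3(ii), $\Phi=\Phi_0$ on $Y_t$. This contradicts the definition of $t_*$.

{\it Step 5. The remaining leaves.} Let $I_j$ be the closed set of those $\lambda$ whose $J_j$-leaf lies in $\bar Z$. Since $p_0$ was arbitrary, $\Phi_0$ is a matching on the union of the leaves with $\lambda\notin I_1$. This union contains $O$, so $\Phi_0=\id$ on $O$. As $\Phi_0$ is a bijection, it follows that $\Phi_0(Z)=Z$ and $I_1=I_2$.

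For $\lambda$ in the interior of $I_1$, both leaves lie in the interior of $\bar Z$, which is $Z$. There $\Phi_0$ is holomorphic by Lemma 2.3(iii). So the smooth map $\Phi_0$ is holomorphic on a dense open set, hence everywhere.
\end{proof}

\sub{3.2}{Proof of Theorem 1.1}

Theorem 3.1 gives a biholomorphism between the twistor spaces of the two fields,
$$
\beta_2^{-1}\circ\Phi_0\circ\beta_1:(z,\mu)\mapsto(\tilde z,\tilde\mu).
$$
We show that $\tilde z=z$.

The curve $\zeta\mapsto(0,\zeta)$ is holomorphic for both structures, so it is the leaf $\lambda=0$ of both. Hence $\tilde z=z$ and $\tilde\mu=0$ when $\mu=0$, and $\tilde\mu$ vanishes nowhere else. The form $d\tilde z-\tilde\mu^2d\bar{\tilde z}$ has type $(1,0)$. Evaluating it on $\pa_{\bar\mu}$ shows that $\tilde z=z+a(z)\mu+O(|\mu|^2)$. Evaluating it on \eqref{muX} gives $\pa_{\bar z}(N_1a)=0$. By Lemmas 2.2(v) and 2.3(i), $a=O(\jp z^{-\gamma})$. Thus $a=0$ by Liouville's theorem.

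Fix $z$, and consider the holomorphic disc $u(\mu)=(\tilde z,\tilde\mu)$. The map $\Phi_0-\id$ vanishes on $O$, so it vanishes to infinite order on $G$. By Lemma 2.2(vi), $u$ is smooth on the closed disc and $|\tilde\mu|=1$ on the circle.

Pull back by $u$ the form $\xi$ of the second field. Write $\tilde\mu=\varrho e^{i\psi}$ and $e^{-i\psi}d\tilde z=e_1+ie_2$. Then
$$
u^*\xi=\frac{N_2}2\Bigl(\frac{d\tilde z}{\tilde\mu}+\tilde\mu\,d\bar{\tilde z}\Bigr)=\frac{N_2}2\bigl[(\varrho^{-1}+\varrho)e_1+i(\varrho^{-1}-\varrho)e_2\bigr].
$$
This form is bounded, because $a=0$ and $\tilde\mu$ has a simple zero. Since $\Omega$ has type $(2,0)$, we have $u^*\Omega=0$, that is,
\begin{equation}
d(u^*\xi)=m_2\,e_1\wedge e_2.\label{dxi}
\end{equation}
By boundedness, this holds in the sense of distributions across $\mu=0$. The right side is real, so $\im u^*\xi=dH$ for a Lipschitz function $H$. On the circle $dH=0$, so $H$ is constant there.

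The form $(\varrho^{-1}-\varrho)e_1+i(\varrho^{-1}+\varrho)e_2$ has type $(1,0)$ on the disc. Therefore
$$
\re u^*\xi=-\Bigl(\frac{1+\varrho^2}{1-\varrho^2}\Bigr)^2*dH,\qquad
e_1\wedge e_2=\frac{4\varrho^2}{N_2^2(1-\varrho^4)}\,\re u^*\xi\wedge dH .
$$
The real part of \eqref{dxi} is thus a linear elliptic equation for $H$ in divergence form. It has locally bounded coefficients and no term of order zero. By the strong maximum principle, $H$ is constant. Hence $e_2=e_1=0$ and $\tilde z\equiv z$.

On the circle, Lemma 2.2(vi) now says the following. If a trajectory of the first field passes through $z$, then so does the trajectory of the second field with the same $(\theta_-,p_-)$, at a parameter value that varies continuously. So the two trajectories coincide up to orientation. The orientations agree for large $|p_-|$, hence always by connectedness. Thus the curvatures $k$ in \eqref{X} are the same, and so are the fields.\hfill$\Box$

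\sub{3.3}{Proof of Proposition 1.1}

If $\sup V_0\ge E$, a small perturbation gives $\sup V>E$. We may then change $V$ inside $\{V>E\}$ without changing $a_E$.

Otherwise, regard $\rho=rN$ as a function of $s=\log r$. It runs from $0$ to $\infty$, and $\rho'\le0$ somewhere. After a small radial perturbation, $\rho'(s_2)<0$ at a point where $\rho(s_2)$ is a regular value. Let $s_1$ be the largest $s<s_2$ with $\rho(s)=\rho(s_2)$, so that $\rho'(s_1)>0$. Choose $s_3>s_2$ with $\rho(s_3)<\rho(s_2)$.

Add the same small bump function of $\rho$, supported near $\rho(s_2)$, to the two local inverse functions $s_1(\rho)$ and $s_2(\rho)$. This defines a different smooth potential. Incoming trajectories with $|p|\ge\rho(s_3)$ do not reach the modified region. The others cross both modified annuli without turning. The polar angle swept in a crossing is $\int p(\rho^2-p^2)^{-1/2}ds$, and the changes in the two annuli cancel. So $a_E$ is unchanged.\hfill$\Box$

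\section{Proof of Lemmas 2.1, 2.2, 2.3}

\sub{4.1}{Proof of Lemma 2.1}

On the surface $\{x\cdot e=0\}$, the background satisfies
$$
X(x\cdot e)=1+k\,x\cdot e^\bot=\bigl((rN_0)'\pm rm_0\bigr)/N_0\ge c>0 .
$$
This persists for nearby fields. So each orbit crosses this surface at most once, and $|x|$ is monotone before and after. A bounded half orbit would accumulate on an orbit along which $|x|$ is constant, and this is impossible. Hence every orbit crosses exactly once and escapes in both directions.

Let $(x,\theta)\in D_+$ with $|x|$ large. We solve $\theta(s)=\theta+\int_0^sk$ and $x(s)=x+\int_0^se(\theta(s'))ds'$ by contraction in the supremum norm of $\theta(\cdot)$. This gives $|x(s)|\ge c(|x|+s)$. Differentiating the equations gives, by induction,
$$
|\pa_x^j\pa_\theta^l\,k(x(s),\theta(s))|\le C_{jl}(|x|+s)^{-1-\alpha}|x|^{-|j|},
$$
with continuous dependence on the field. The symbol estimates follow from
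$$
\theta_+-\theta=\int_0^\infty k\,ds,\qquad p_+-x\cdot e^\bot=-\int_0^\infty k\,x\cdot e\,ds .
$$
For bounded $x$, we first follow the flow for a bounded time. The region $D_-$ is treated in the same way.

For the background, $N_0\,x\cdot e^\bot-\int_r^\infty sm_0(s)ds$ is constant along orbits and equals both $p_+$ and $p_-$. On $\{x\cdot e=0\}$ it is a strictly increasing function of $x\cdot e^\bot$. Restricting $(\theta_\pm,p_\pm)$ to this surface gives the statements on $S_0$ and $S_0^{-1}S$.

The form $\Omega$ descends to the space of orbits. Evaluating it far along an orbit shows that it equals $d\theta_\pm\wedge dp_\pm$. So $S$ preserves area. If two fields have the same function $\theta_+(\theta_-,p_-)$, then the difference $f$ of their functions $p_+$ satisfies $d\theta_+\wedge df=0$. The level curves of $\theta_+$ are graphs over $p_-\in\R$, and $f\to0$ as $|p_-|\to\infty$. Hence $f=0$.\hfill$\Box$

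\sub{4.2}{Proof of Lemma 2.2}

{\it Step 1. The background.} In Steps 1 and 2 we omit the index $0$ on $N$ and $m$. Put $\psi=\theta-\arg x$, $\rho=rN$ and $A(r)=-\int_r^\infty sm(s)ds$. The function
$$
P=N\,x\cdot e^\bot+A=A-\rho\sin\psi
$$
satisfies $XP=0$. By \eqref{regular}, the intervals $[A-\rho,A+\rho]$ increase strictly with $r$. For $x\ne0$, the function $P$ maps the fibre over $x$ conformally onto the complement of this interval in the Riemann sphere. The half $\pm x\cdot e(\vartheta)>0$ corresponds to $\mp\im P>0$.

We have $\rho\cos\psi=q(r,P)$, where $q(r,p)=(\rho^2-(p-A)^2)^{1/2}$ is the branch asymptotic to $ip$. Define
$$
u(r,p)=\int_0^r\frac{(N'/N)(s)\,(p-A(s))+s\,m(s)}{q(s,p)}\,ds,\qquad \omega_0=\theta-u(r,P)+i\log N(0).
$$
The numerator is $\rho k$ and $Xr=\cos\psi$, so $X\omega_0=0$.

The function $i\log N(0)-u(\infty,p)$ is holomorphic off $\R$ and continuous up to $\R$ from either side. It tends to $0$ at infinity, and its jump across $\R$ is $\delta_0$. It is therefore the Cauchy integral of $\delta_0$. Call it $h_-$ for $\im p\ge0$ and $h_+$ for $\im p\le0$. Extend $\delta_0$ to a function in $S^{-\alpha}(\C)$ whose $\bar\pa$ derivative vanishes to infinite order on $\R$. Then extend $h_\pm$ to $\C$ by the relation $h_--h_+=\delta_0$. The functions $h_\pm$ are smooth, and for large $p$ they equal $c_1/p$ modulo $S^{-\alpha}$. Put
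$$
T_\pm(\theta,p)=(\theta+h_\pm(p),\,p),\qquad \varphi=\im h_\pm\ \text{ on }\ \mp\im p\ge0 .
$$

On $|\mu|=1$ we have $(\omega_0,P)=T_\pm(\theta_\pm,p_\pm)$, which is smooth. Since $\omega_0-\theta$ is continuous and holomorphic on each fibre, it is smooth on the closure of $\cal T$. At $\mu=0$ we have $e^{i\omega_0}/\mu=1/N$. So
$$
\beta_0=(e^{i\omega_0},\,2ie^{i\omega_0}P)
$$
is holomorphic on $\cal T$, and $\beta_0(z,0)=(0,z)$.

Consider a complex curve $\{P=p\}$ with $p\ne A(0)$. It is parametrized by $r$ and $\arg x$, and on it $\omega_0-\arg x$ depends only on $r$. The holomorphic function $\omega_0$ thus has no critical point on this curve. So $\im\omega_0$ is strictly monotone in $r$, and it runs from $+\infty$ to $\varphi(p)$. The curve $\{P=A(0)\}$ is the fibre over $0$, on which $\omega_0-\theta$ is constant. Hence $\beta_0$ is a biholomorphism onto $Z_0=\{\Lambda=0\}\cup\{\im\omega>\varphi(p)\}$.

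{\it Step 2. Estimates for the background.} Let $\chi_\pm$ be a partition of unity in the variable $x\cdot e(\vartheta)/\jp x$, subordinate to $D_\pm$. Let $\chi(\eta)$ equal $1$ for $\eta\le1$ and $0$ for $\eta\ge2$. For large $|x|$, put
$$
f=\omega_0-\theta-\chi\sum_\pm\chi_\pm h_\pm(P)-(1-\chi)\,c_1/P .
$$
Its boundary values $\sum\chi_\pm(\theta_\pm-\vartheta)$ belong to $S^{-\alpha}$. So does $\pa_{\bar\mu}f$, because $|P|$ is comparable to $|x|$ on $D_+\cap D_-\cap\{\eta\le2\}$ and on $\{1\le\eta\le2\}$. By the Cauchy--Pompeiu formula, $f\in S^{-\alpha}$ on the closed disc. Consequently $d\beta_0$ and its inverse are bounded, in the metrics $|d\mu|^2+\jp x^{-2}|dx|^2$ and $|d\Lambda|^2+\jp w^{-2}|dw|^2$, on each set $\{\eta\ge\eta_0>0\}$. The function $c_0$ in (v) is bounded as well.

Introduce the flat map
$$
{\frak b}(x,\theta)=(\theta,\,x\cdot e^\bot(\theta))=\bigl(\theta,\ x\cdot e^\bot(\vartheta)\cosh\eta-i\,x\cdot e(\vartheta)\sinh\eta\bigr),
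$$
and put $F_\pm^0=T_\pm^{-1}(\omega_0,P)$. By the estimate for $f$, we have $F^0_\pm-{\frak b}\in S^{-\alpha}\times S^{-\gamma}$ on $D_\pm\cap\{\eta\le1\}$.

At $\eta=0$ the map $F_\pm^0$ is real, and $\pa_\eta\im F_\pm^0=\pa_\vartheta(\theta_\pm,p_\pm)$. This vector is nonzero and turns with nonzero speed along each orbit, because $X$, $\pa_\vartheta$ and $[X,\pa_\vartheta]$ are independent. The half $\pm x\cdot e(\vartheta)>0$ is mapped by $F^0_\pm$ onto $\{\im\theta>0,\ \mp\im p>0\}$. So the first component of the turning vector is positive on the closed half.

The formula for $\frak b$ now shows that ${\frak b}^{-1}F_\pm^0$ is smooth up to $\eta=0$. If $c$ and $\eta_0$ are small, it is a diffeomorphism of $D_\pm\cap\{0\le\eta\le\eta_0\}$ onto its image. Its $x$ and $\theta$ components differ from those of the identity by elements of $S^{-\gamma}$ and $S^{-\alpha}$.

{\it Step 3. Nearby fields.} Extend a function $\sum f_l(x)e^{il\vartheta}$ to complex $\theta$ as $\sum f_l(x)e^{il\theta}\chi(|l|\eta)$, and cut the result off to $\eta<\eta_0/2$. This operation is continuous on $S^s$. The $\pa_{\bar\theta}$ derivative of the extension is flat at $\eta=0$, meaning that it vanishes there to infinite order.

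Take the difference between $(\theta_\pm,p_\pm)$ and its background value, cut it off inside $D_\pm$, extend it in this way, and add it to $F^0_\pm$. Call the result $F_\pm$. By Lemma 2.1 and the formula for $\frak b$, the difference ${\frak b}^{-1}F_\pm-{\frak b}^{-1}F^0_\pm$ is $O(\ep)$ in $S^{-\gamma}\times S^{-\alpha}$. So $F_\pm=F_\pm^0\circ\Xi_\pm$, where $\Xi_\pm$ is a diffeomorphism of the closure of $\cal T$. It is close to the identity in this sense, and equals the identity for $\eta\ge\eta_0$.

Decrease $c$ so that the cutoffs play no role on $D_\pm$. There $\pa_{\bar\theta}F_\pm$ is flat at $\eta=0$ and $XF_\pm=0$ at $\eta=0$. Hence $XF_\pm$ is flat too.

Next extend $S_0^{-1}S$ from the real cylinder to complex $(\theta,p)$, by the same device after a dyadic decomposition in $p$. The extension is the identity outside a small fixed neighbourhood of the cylinder. It is holomorphic to infinite order along the cylinder, and differs from the identity by $O(\ep)$ in $S^{-\alpha}\times S^{-\gamma}$. Let $R$ be its conjugate by $T_-$. Then $R(G)=G$, where $G$ is the image of the real cylinder under $T_-$.

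On $D_+\cap D_-$ the maps $RT_-F_-$ and $T_+F_+$ agree at $\eta=0$, because $T_+S_0=T_-$ on the cylinder. Both are holomorphic in $\theta$ to infinite order at $\eta=0$. So their difference is flat, and it is $O(\ep)$. With a cutoff we modify $F_+$ so that the two maps coincide on $\{|x\cdot e(\vartheta)|\le c\jp x/2\}$. The properties of $F_+$ listed above are retained.

Define $\beta=\beta_0$ for $\eta\ge\eta_0$. For $\eta\le\eta_0$, define
$$
\beta=\beta_0\Xi_-\ \text{ where }\im(P\circ\Xi_-)\ge0,\qquad \beta=R^{-1}\beta_0\Xi_+\ \text{ elsewhere}.
$$
The formulas agree near the separating hypersurface, which is mapped into $\{\im p=0\}$. Each formula is a diffeomorphism on its own side. So $\beta$ is a diffeomorphism onto the domain $Z$ given by
$$
\im\omega>\im h_-(p)\ \text{ for }\im p\ge0,\qquad R(\omega,p)\in\{\im\omega>\im h_+(p)\}\ \text{ for }\im p\le0 .
$$
This proves the description of $Z$ and $G$ in (ii).

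Near a boundary point, $\beta$ is $\frak b$ composed with smooth changes of coordinates in the source and the target. The map ${\frak b}^{-1}$ sends a smooth map $(\theta,p)$ to a smooth map whenever $\im\theta$ vanishes simply and $\im p$ vanishes with it. This gives (vi).

{\it Step 4. The structure $J$.} On $Z$, let $J$ be the push-forward by $\beta$ of the structure of $\cal T$. On the image of $\{\eta\ge\eta_0\}$, estimate (i) follows from \eqref{muX} and Step 2.

For $\eta\le\eta_0$, the failure of $T_\pm F_\pm$ to be holomorphic is flat at $\eta=0$, and it vanishes for the background. By Taylor's formula it is $O(\ep\eta^l\jp x^{-\alpha})$ for every $l$, together with its derivatives. Passing from $(x,\theta)$ to the coordinates $F_\pm$ costs only finitely many powers of $\eta$ per derivative, since $c\jp p\le\jp x\le C\jp p/\eta$. It follows that $J-J_*$ satisfies (i) on $Z$. It also follows that $J$ agrees to infinite order with $J_*$ on the face $\im p\ge0$, and with $R^*J_*$ on the face $\im p\le0$. In particular the faces are foliated by complex curves.

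The difference $R^*J_*-J_*$ is flat on $G$ and is supported near $G$. For large $L$, let $\Pi$ be the part of $\{y_1\le-4L|y_2|\}$ that lies in a suitable closed neighbourhood of $G$. On $O$, put $J=J_*$ on the side $\im p>0$ of $\Pi$ and $J=R^*J_*$ on the other side. Inside $\Pi$, interpolate the defining matrices of these structures with a cutoff function of $y_2/y_1$. Flatness makes the result smooth on $\C^2$, and preserves (i). Properties (iii)--(v) follow from the construction, with the coordinates in (iv) given by $T_-^{-1}$.\hfill$\Box$

\sub{4.3}{Proof of Lemma 2.3}

A map $u$ is $J$-holomorphic if and only if $\pa_{\bar\zeta}u=Q(u)\overline{\pa_\zeta u}$, where by Lemma 2.2(i)
$$
Q=\begin{pmatrix}O(\ep\jp w^{-\alpha})&O(\ep\jp w^{-1-\alpha})\\ O(\ep\jp w^{-\gamma})&O(\ep\jp w^{-\alpha})\end{pmatrix}.
$$
Consider the scale invariant H\"older spaces $C^{1,1/2}$ with weight $\jp\zeta^{-\gamma}$ and $C^{0,1/2}$ with weight $\jp\zeta^{-1-\gamma}$. Since $0<\gamma<1$, the Cauchy transform is a bounded inverse of $\pa_{\bar\zeta}$ between them. The equation for $u-(\lambda,\zeta)$ is then a contraction on a small ball. Differentiation in $\lambda$ and elliptic regularity give (i). In particular, $\Gamma$ is a diffeomorphism.

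Under the assumptions of (ii), $\pa_{\bar\zeta}u=O(\ep\jp\zeta^{-1-\gamma})$. Subtracting the Cauchy transform and applying Liouville's theorem gives the expansion. If $A=1$ and $A'=0$, then the difference $d=u-\Gamma(\lambda',\cdot)$ tends to $0$ and satisfies
\begin{equation}
|\pa_{\bar\zeta}d|\le C\ep\bigl(|\pa_\zeta d|+|d|/\jp\zeta\bigr).\label{diff}
\end{equation}
Also $\nabla d\in L^l$ for $2/(1+\gamma)<l<2$. The Calder\'on--Zygmund and Hardy inequalities in $L^l$ give $d=0$.

For (iii), the fields $\pa_{\re\lambda}\Gamma$ and $\pa_{\im\lambda}\Gamma$ solve the linearized equation along the leaf. Since $J$ is integrable near the leaf, this equation is $J$-linear. So $d=\pa_{\im\lambda}\Gamma-J\pa_{\re\lambda}\Gamma$ solves it too, and satisfies \eqref{diff}. By (i) it has the decay used above. Hence $d=0$.\hfill$\Box$

\section{Proof of Lemma 2.4}

We abbreviate plurisubharmonic to psh. Besides standard facts on Stein manifolds [Ho], we use the following theorem of Catlin [C] and Hanges and Jacobowitz [HJ]; see also [GG, Theorem 1.2].

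\vskip 2mm
{\it Suppose that an integrable almost complex structure is smooth up to a smooth strictly pseudoconvex boundary. Then near each boundary point there are holomorphic coordinates that form a smooth diffeomorphism up to the boundary.}

\sub{5.1}{Preliminary lemmas}

The first lemma is the classical Hartogs--Levi theorem, in a form that allows corners and critical points.

\stm{Lemma 5.1}{Let $\chi$ be continuous near $0\in\C^2$, with $\chi(0)=0$ and $\chi-c|z|^2$ psh for some $c>0$. Then every bounded holomorphic function on $\{\chi>0\}$ agrees near $0$ with a function holomorphic at $0$.}

\begin{proof}
Work in a small ball $B$ of radius $r$. Extend the function by zero to a function $f$, and put $a=\bar\pa f$. The set $U=\{z\in B:\chi-c|z|^2<-cr^2/2\}$ is pseudoconvex and Runge. Let $\psi\in C_0^\infty(B)$ equal $1$ for $|z|\le0.8r$. Then $\bar\pa(\psi a)$ has compact support in $U$. It annihilates entire $2$-forms, hence all holomorphic $2$-forms on $U$. By Serre duality it equals $\bar\pa a'$, with $a'$ compactly supported in $U$. So $\psi a-a'=\bar\pa v$, with $v$ compactly supported in $B$. The function $f-v$ is holomorphic near $0$.

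Let $|z_0|<r/4$ and $\chi(z_0)>0$. By the maximum principle, the component of $\{\chi-c|z-z_0|^2>\chi(z_0)/2\}$ that contains $z_0$ reaches $\pa B$. It avoids $U$ and $\{\chi\le0\}$. So $v$ is holomorphic on it, and $v(z_0)=0$.
\end{proof}

\stm{Lemma 5.2}{Let $\Phi$ be a matching near $z$, with $|\Phi|_1\le1$ at $z$ and with $z,\Phi(z)\notin\Pi$. Suppose that at these two points the derivatives of $J_1-J_*$ and $J_2-J_*$ of order at most $3$ are bounded by a small number $\ep'$. Then the Levi form of $|\Phi|_1^2$ at $z$ is at least $-C\ep'$.}

\begin{proof}
Choose holomorphic charts at $z$ and $\Phi(z)$. Normalize their purely holomorphic Taylor coefficients to be those of the identity. The Cauchy--Riemann equations determine the other coefficients recursively, so the $3$-jets are within $C\ep'$ of the identity. In these charts $\Phi$ becomes a holomorphic map $F$, and $|\Phi|_1^2={\cal E}(z,F,F')$. The $2$-jet of ${\cal E}(z,w,M)$ is within $C\ep'$ of that of $|w-z|^2+|M-I|^2$. On a unit vector $v$, the Levi form is therefore at least $c|F''v|^2-C\ep'(1+|F''v|^2)$.
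\end{proof}

It follows that $|\Phi|_1^2+s_0$ is strictly psh on $Z$ wherever $|\Phi|_1\le1$ and $\Phi\notin\Pi$, for a suitable function $s_0$ of small oscillation. In the charts of Lemma 2.4 we take
\begin{equation}
s_0=C\ep\bigl((\im\omega)^2+|q|^2\bigr)\qquad\text{or}\qquad s_0=C\ep\bigl((\im\omega)^2+|p|^{-\gamma}\bigr).\label{s0}
\end{equation}
In a bounded chart in which both structures are $\ep'$-close to the standard one, we take $s_0=C\ep'|z|^2$.

\stm{Lemma 5.3}{In such a chart $U$, let $K$ be relatively closed and let $\chi$ be continuous. Put $K_t=K\cap\{\chi\le t\}$. Suppose that $\Sigma=K\cap\{\chi\ge t_0\}$ is compact. Suppose that near each point of $\Sigma$ an increasing function of $\chi$ is the maximum of at most two smooth strictly psh functions. Let $\Phi$ be a matching on $U\setminus K$ with $|\Phi|_1\le\delta$. Let $\delta_1=(\delta^2+\operatorname{osc}_\Sigma s_0)^{1/2}$ be sufficiently small. Assume one of the following.
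\begin{itemize}
\item[(a)] $K$ is defined by finitely many inequalities $\psi\le0$ with $\psi$ smooth and strictly psh, and $\dist(\Sigma\cap\bar Z,\Pi)>10\delta_1$.
\item[(b)] $U\setminus K$ is downward closed in $U$, downward segments reach $O$ within $U$, and $\chi$ increases strictly downward. For each $z_0\in G\cap K$ with $\chi(z_0)>t_0$, the existence near $z_0$ of a matching on $\{\chi>\chi(z_0)\}$ with bounded differential implies the existence of a matching on a neighbourhood of $z_0$.
\end{itemize}
Then $\Phi$ extends to a matching on $U\setminus K_{t_0}$ with $|\Phi|_1\le\delta_1$.}

\begin{proof}
The function $\chi$ has no local maximum on $\Sigma$. By unique continuation, an extension to $U\setminus K_t$ is therefore unique. For large $t$ we have $K_t=K$. So it suffices to show that an extension to $U\setminus K_t$ with $|\Phi|_1\le\delta_1$, where $t>t_0$, can be continued to a lower level with the same bound.

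Put $d(z)=\min(1,\dist(z,\Pi))$. As long as $|\Phi|_1\le2\delta_1$, we have
\begin{equation}
|W(z)|\le d(z)/5\qquad\text{on the part of }\Sigma\text{ where }\Phi\text{ is defined}.\label{range}
\end{equation}
In case (a) this follows from the assumption. In case (b) we integrate $dW$ along the downward segment to $O$, whose length is at most $Cd(z)$.

Let $z_0\in K$ with $\chi(z_0)=t$. We extend $\Phi$ to a neighbourhood of $z_0$. If $z_0\in O$, we use the identity. If $z_0\in G$, we are in case (b) and we use the assumption.

Otherwise $z_0\in\bar Z\setminus G$. By the argument for \eqref{range}, $\Phi$ maps nearby points into a compact subset of the ball of radius $d(z_0)/2$ about $z_0$. This ball is a Stein manifold for $J_2$. Embed it in some $\C^l$ and apply Lemma 5.1 to the components of $\Phi$. The extension stays in the ball by the identity theorem. In case (a), we apply Lemma 5.1 to the maximum of all the functions that define $K_t$, so the extension agrees with $\Phi$ off $K_t$. In case (b), we apply it to the convexified $\chi-t$. Agreement then holds because the complement of $K_t$ in a small box about $z_0$ is connected.

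If $z_0\in\pa Z\setminus G$, we must also check that the extension is the identity on $O$. A complex curve in $\pa Z$ passes through $z_0$, and on it $\chi$ exceeds $t$ arbitrarily near $z_0$. So $O\cap\{\chi>t\}$ accumulates at $z_0$, and unique continuation applies.

The germs just constructed are unique, so they patch together along the compact set $K\cap\{\chi=t\}$. We obtain a matching on $U\setminus K_{t'}$ for some $t'<t$, with $|\Phi|_1\le2\delta_1$.

To restore the bound, let $t''>t'$, and consider a maximum point of $|\Phi|_1^2+s_0$ on $K\cap\{\chi\ge t''\}$. Suppose that it lies in $Z$ and in the interior of $K$. The zero set of the Levi polynomial of an active branch of $\chi$ contains a complex curve through this point, along which $\chi$ does not decrease. By \eqref{range} and Lemma 5.2, $|\Phi|_1^2+s_0$ is strictly subharmonic on this curve. This is a contradiction. So the maximum is attained on $\pa K$ or outside $Z$, where $|\Phi|_1\le\delta$. Hence $|\Phi|_1\le\delta_1$.
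\end{proof}

\sub{5.2}{Continuation across the edge}

\stm{Lemma 5.4}{Let $z_0\in G$. Let $\chi=\chi^0+\kappa|\im p|$, with $\kappa>0$ and $d\chi^0(z_0)=-d\im\omega+O(\ep)$. If there is a matching $\Phi$ with bounded differential on $\{\chi>\chi(z_0)\}$ near $z_0$, then there is a matching on a neighbourhood of $z_0$.}

\begin{proof}
Make a real affine change of the coordinates of Lemma 2.2(iv). We obtain coordinates $z=(a,b)$ centred at $z_0$, with $b$ proportional to $p-p(z_0)$. Write $y=(y_1,y_2)=\im z$ from now on. Then $G=\{y=0\}$, and $J_1,J_2$ are standard to infinite order on $G$. By Lemma 2.2(iii), we can arrange that near $0$
$$
|y_1|\le|y_2|/2\ \text{ on }\pa Z,\qquad \Pi\subset\{y_1\le-|y_2|\},\qquad d\chi^0(0)=\ell=\re\nu-y_1 .
$$
Here $\nu$ is a complex linear form with real coefficients, possibly zero. The downward direction is that of decreasing $y_1$. After changing $\kappa$, we may assume that $\kappa\le1$ and that $\Phi$ is defined where $\ell+\kappa|y_2|>o(|z|)$.

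Dilate by the factor $1/r$ and let $r\to0$. Both structures then converge in $C^\infty$ to the standard one. Integration along downward segments gives $|W|\le C|y|$. So any limit of the dilated $W$ is holomorphic on the cone $\{\ell+\kappa|y_2|>0\}$. It vanishes for $y_1<-|y_2|/2$, hence on the whole cone. By elliptic estimates, $|\Phi|_1=o(1)$ on compact subsets of this cone.

The edge may be concave, and then the theorem on boundary coordinates does not apply. We first continue $\Phi$ until the remaining set lies in a convex wedge.

{\it Step 1. An approximate wedge.} Put $\zeta=\nu+ia$, so that $\re\zeta=\ell$ and $(\zeta,b)$ are coordinates. Let $B=\{|\zeta|<1,\ |b|<1\}$ and $K^0=\bar B\cap\{\ell+\kappa|y_2|\le0\}$. The function
$$
\chi_1=\ell+\tfrac14\re\zeta^2-\tfrac\kappa8\re b^2+\tfrac\kappa4|y_2|
$$
is psh for the standard structure. On $K^0$ we have $-1\le\ell\le-\kappa|y_2|$, and therefore
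$$
\chi_1\le-\tfrac\kappa8(|\zeta|^2+|b|^2).
$$
On $K^0\cap G$ we have $\nu\in[-1,0]$ and $\chi_1\le\nu+\nu^2/4$.

For small $\sigma>0$, define
$$
u(\nu)=\re\Bigl(\sigma s+\frac{\sigma^2s}{s+\sigma}\Bigr),\qquad s=\sqrt\nu,\quad\re s\ge0 .
$$
The derivative in $s$ of the expression in brackets is $\sigma+\sigma^3/(s+\sigma)^2$. Its real part is nonnegative on the imaginary axis, so $u$ is subharmonic across the slit $\nu\le0$, and hence on $\C$. Moreover:
\begin{itemize}
\item $|u|\le\sigma|\nu|^{1/2}+\sigma^2$;
\item on $[-1,0]$, $u=\sigma^2|\nu|/(\sigma^2+|\nu|)\le-\nu-\nu^2/4$;
\item near $0$, $u=2\sigma\re s-\re\nu+O(|\nu|^{3/2})$.
\end{itemize}
Fix $\sigma$ small. Then $\chi_2=\chi_1+u(\nu)$ is psh, and
$$
\chi_2\le0\ \text{ on }K^0\cap(G\cup\pa B),\qquad \chi_2\ge-y_1+\tfrac\kappa4|y_2|-C|z|^{3/2}.
$$

Let $t_0>0$. Approximate $\chi_2$ uniformly by a smooth strictly psh function $\chi_3$. Enlarge $K^0$ slightly to $K=\{\ell+\kappa|y_2|+\sigma'(|z|^2-C)\le0\}$, where $C>\max_{\bar B}|z|^2$. If the approximations are close enough, then $K\cap\{\chi_3\ge t_0\}$ is compact in $B$ and disjoint from $G$. For small $r$, Lemma 5.3(a) gives a matching on $B\cap\{\chi_2>2t_0\}$ with $|\Phi|_1=o(1)$.

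Take $t_0=r_1^{3/2}$ with $r_1$ small, and dilate again by $1/r_1$. We obtain a matching with $|\Phi|_1=o(1)$ on
$$
U\cap\{-y_1+\tfrac\kappa4|y_2|>t_1\},\qquad U=\{|\re z|<1,\ |y_1|<1,\ |y_2|<1\}.
$$
Here $t_1=Cr_1^{1/2}$ is as small as we wish.

{\it Step 2. An exact wedge.} Let $K$ be the complement of this set in $U$. Let $\psi(\re z)\ge0$ be smooth, zero near $0$, positive on the unit circle, and with Hessian at most $1$. Put
$$
\chi_4=-y_1+\tfrac\kappa8|y_2|+\tfrac\kappa{100}\bigl(|y|^2-\psi(\re z)\bigr).
$$
Both branches of $\chi_4$ are strictly psh for small $r$, and $\chi_4$ increases strictly downward. We have $\chi_4\le0$ on $G$. On $K$,
$$
\chi_4\le-\tfrac\kappa{20}(|y_1|+|y_2|)-\tfrac\kappa{100}\psi+2t_1,
$$
which is negative near $\pa U$ if $t_1$ is small. Apply Lemma 5.3(b) with $t_0=0$. Its assumption on edge points is vacuous.

Put $C_j=\{y_1\ge j\kappa|y_2|/48\}$. We now have a matching $\Phi$ near $0$ on the complement of $C_6$, with $|W|\le o(1)|y|$ and $dW$ bounded. Fix $r$ so that the factor $o(1)$ is much smaller than $\kappa$.

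{\it Step 3. Filling the wedge.} Near $0$, the domain $D=\{y_1>|y|^2\}$ is strictly pseudoconvex and avoids $\Pi$. It contains $C_1\setminus G$, and its boundary contains $G$. By the theorem quoted above, there are $J_j$-holomorphic coordinates $f_j$ on $D$, for $j=1,2$, that are smooth up to the boundary. Extend them to diffeomorphisms of a neighbourhood of $0$. In this step $\bar\pa$ refers to the coordinates $f_1$. The corresponding structure equals $J_1$ on $D$, so it is standard to infinite order on $G$.

Let $\psi(y)$ be smooth and homogeneous of degree $0$, with $\psi=1$ off $C_4$ and $\psi=0$ on $C_5$. The map $\tilde F=f_2\circ(\id+\psi W)$ is Lipschitz. It is holomorphic in the interior of $C_1\setminus C_4$, because $\Phi$ maps this set into $D$.

Let $\vartheta=\bar\pa\tilde F$ on $C_1$, and $\vartheta=0$ elsewhere. This form is bounded and supported in $C_4$. It is closed off $G$, hence closed everywhere, since $G$ has codimension $2$. Solve $\bar\pa v=\vartheta$ near $0$ with $v$ continuous. The function $\chi_5=-y_1+3\kappa|y_2|/48+|y|^2$ is strictly psh, and $\chi_5\le0$ on $C_4$ near $0$. By Lemma 5.1 we may subtract a holomorphic map so that $v=0$ on $\{\chi_5>0\}$. In particular, $v=0$ off $C_3$ and on $G$.

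Thus $F=\tilde F-v$ is continuous on $C_1$ and holomorphic in its interior. It equals $f_2\circ\Phi$ on $C_1\setminus C_3$, and it equals $f_2$ on $G$. By Cauchy's estimates, $|dF|\le C/|y|$ on smaller wedges.

Let $z'\in G$, and let $e$ be a real unit vector in the direction cone of such a smaller wedge. Put $g(\tau)=(F-f_2)(z'+\tau e)$ for $\im\tau\ge0$, and $g=0$ for $\im\tau<0$. Then $g$ is continuous. Since the structures are standard to infinite order on $G$, we have $|\pa_{\bar\tau}g|\le C|\im\tau|^2$. The Cauchy--Pompeiu formula gives $g=g(0)+c'\tau+O(|\tau|^2)$. The affine part is zero, because $g$ vanishes in the lower half plane. Hence $F-f_2=O(|y|^2)$ on smaller wedges. By Cauchy's estimates, $dF$ is bounded on $C_2$.

So $f_2^{-1}\circ F$ maps $C_2\setminus G$ into $D$ near $0$, and it is $(J_1,J_2)$-holomorphic there. It agrees with $\Phi$ on $C_2\setminus C_3$. Together they define a Lipschitz map near $0$ that is holomorphic off $G$. This map is smooth by elliptic regularity. It is the identity on $O$ by unique continuation.
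\end{proof}

\sub{5.3}{End of the proof}

Under the assumptions of Lemma 2.4, both branches of $e^{C\chi}$ are strictly psh near $\Sigma$ when $C$ is large. Lemma 5.4 verifies the condition on edge points in Lemma 5.3(b). The functions \eqref{s0} have oscillation at most $C\ep$. Lemma 5.3 with $t_0=0$ therefore gives the extension, with $|\Phi|_1\le C'\sqrt\ep$.\hfill$\Box$

\end{document}
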